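\documentclass[aps,pra,onecolumn]{revtex4}

\usepackage{amssymb,amsmath}

\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Exact multi-component nonlinear waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}

The generalized fourth-order equation proposed by Adamashvili for two-component nonlinear waves is studied without the envelope approximation. The sine nonlinearity is considered, with a four-parameter family of coefficients that includes a regularized sine-Gordon equation. For every $N\ge2$ it is proved that the equation has exact vector breathers with $N$ rationally independent frequencies. They exist for all time, decay exponentially in space and emit no radiation. They consist of a carrier and $N-1$ pairs of components at the sum and difference frequencies and wave numbers. Their shape and parameters are given explicitly to leading order, with an error bound that is uniform in time. The proof combines a reduction in a basis of Legendre functions with a convergent Kolmogorov-Arnold-Moser iteration, and does not use integrability.

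\vskip+0.2cm
\emph{Keywords:} Multi-component nonlinear waves, Quasi-periodic breathers, Regularized sine-Gordon equation, KAM theory.
\end{abstract}

\maketitle

\section{Introduction}

Oscillating solitary waves fall into two classes. A scalar breather has one frequency in its rest frame, and the nonlinearity generates only the multiples of this frequency. A vector breather has two or more. If they are incommensurate, their combinations are dense on the real axis, and any combination that falls into the spectrum of linear waves can carry energy away from the pulse. It therefore matters whether a vector breather obtained by an asymptotic expansion corresponds to a true localized solution.

Adamashvili \cite{A1} introduced a generalized equation that contains the sine-Gordon, Born-Infeld and cubic Boussinesq-type equations. He reduced it to coupled nonlinear Schr\"odinger equations and obtained a pulse with a hyperbolic secant envelope and two components, at the sum and difference frequencies and wave numbers. The method was later applied to sixth-order equations \cite{A2} and is reviewed in Ref.~\cite{A3}. These solutions are formal: the expansion stops at the third order and the remainder is not estimated.

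Several rigorous results bear on this problem. The nonlinear Schr\"odinger approximation is valid on a long but finite time interval \cite{KSM}. Klein-Gordon equations have pulses with one internal frequency on long spatial intervals or with small tails \cite{GS,Lu}, but truly localized breathers are exceptional for them \cite{De,GGSZ}. Localized time-periodic solutions exist for equations with suitable space-dependent coefficients \cite{BCLS,HOR}. Quasi-periodic breathers have been constructed in lattices \cite{Y1,FLS}, and quasi-periodic solutions of regularized wave equations on compact domains \cite{Y2}. For a real scalar wave equation with constant coefficients on the line, the only exactly localized waves with several independent frequencies known to us are the multi-breathers of integrable equations. This raises the question of whether the generalized equation has such solutions when its fourth-order terms are present.

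We prove that it does, with any number of frequencies, when the dispersion relation is flat in the frame of the pulse. The simplest case is the equation $U_{tt}-U_{zz}-bU_{zztt}+\sin U=0$ of Ref.~\cite{BKM} at $b=1$. The closest earlier work on this equation is that of Bogdan and Charkina \cite{CB,BC}. They observed that as $b\to1$ the continuous spectrum shrinks to a point, the kink acquires infinitely many internal modes, and the width of the approximate small breather ceases to depend on its amplitude. They also reported a splitting of the breather frequency in simulations at $b=0.9$. Here we find the even internal modes of the small breather, and show that arbitrarily many of them can be excited together in an exact solution.

The tools are those of Kolmogorov-Arnold-Moser (KAM) theory. Amplitudes are made into parameters by a normal form, as in Ref.~\cite{KP}. The iteration follows Ref.~\cite{EK}, with complex parameter neighborhoods as in Ref.~\cite{Po}. The treatment of frequencies with a finite limit point by means of smoothing perturbations is due to Yuan \cite{Y2}. In our problem the frequencies depend only weakly on the parameters and one of them is arbitrarily large, so we prove the convergence directly.

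Section II reduces the equation to a normal form and establishes its non-resonance and non-degeneracy. Section III removes the remaining perturbation. The exact vector breather is stated as a theorem in Section IV. Special cases and the limits of the result are discussed in Section V.

\section{The reduction method}

We consider the generalized equation of Ref.~\cite{A1}, keeping the sine term of its nonlinearity:
\begin{equation}\label{ge}
\alpha U_{tt}+\beta U_{zz}+\gamma U_{zt}+\delta U_{zzzz}+\mu U_{zzzt}+\nu U_{zztt}+\rho U_{zttt}+\vartheta U_{tttt}=-\alpha_0^2\sin U,\qquad \alpha_0\ne0 .
\end{equation}
Choose any frequency $\om$, wave number $k$, velocity $V_0$ and width $\ell>0$ with $\om\neq kV_0$, and put
\begin{equation}\label{sy}
s=\om t-kz,\qquad y=\frac{z-V_0t}{\ell},\qquad
\pa_s=\frac{\pa_t+V_0\pa_z}{\om-kV_0},\qquad \pa_y=\ell\,\frac{k\pa_t+\om\pa_z}{\om-kV_0}.
\end{equation}
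We take the coefficients for which the left-hand side of Eq.~\eqref{ge} is $\alpha_0^2(U_{ss}-U_{yy}-U_{ssyy})$. The equation becomes
\begin{equation}\label{fb}
(1-\pa_y^2)(U_{ss}+U)=U-\sin U .
\end{equation}

This family is singled out by the requirement that the linear waves, seen from the pulse, fill no interval of frequencies. Indeed, suppose that the dispersion polynomial of Eq.~\eqref{ge}, including its constant term $\alpha_0^2$, has infinitely many real zeros $(k',\om')$, and that $\Delta=\om'-V_0k'$ fills no interval on them. Then $\Delta$ takes finitely many values, so the polynomial vanishes on a line $\Delta=\Delta_0\ne0$. Being even, it equals $\alpha_0^2(1-\Delta^2/\Delta_0^2)(1+g)$ with a quadratic form $g(k',\om')$. If $g$ is a multiple of $\Delta^2$, Eq.~\eqref{ge} is an ordinary differential equation. Otherwise $g\ge0$, since the conic $g=-1$ would produce an interval. A definite $g$ gives an elliptic factor and an ill-posed Cauchy problem. The remaining case, $g$ of rank one, is Eq.~\eqref{fb}.

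The coefficients of Eq.~\eqref{ge} will not appear again until Section V, and we reuse their letters. Positive constants $c,C$ may change from line to line. They do not depend on the small parameters or on the step of the iteration.

\subsection{The basis and the phase space}

Let $x=\tanh y$. For a function $a=\hat a(x)\sech y$, differentiation gives
\begin{equation}\label{leg}
(1-\pa_y^2)a=\sech^3y\;\mathcal D\hat a,\qquad \mathcal D=-(1-x^2)\pa_x^2+4x\pa_x+2,\qquad \mathcal DP_n'=n(n+1)P_n',
\end{equation}
where $P_n$ is the Legendre polynomial. We work with even functions of $y$, so all mode indices are odd. Define
\begin{equation}\label{psi}
\psi_n=c_nP_n'(x)\sech y,\qquad c_n^2=\frac{2n+1}{2n^2(n+1)^2},\qquad \mu_n=\frac{2}{n(n+1)},\qquad
\varphi=\sqrt2\sech y=\sqrt{M_0}\,\psi_1,
\end{equation}
with $M_0=16/3$. The orthogonality of the $P_n'$ with weight $1-x^2$ yields
\begin{equation}\label{orth}
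\int(\psi_n'\psi_{n'}'+\psi_n\psi_{n'})\,dy=\delta_{nn'},\qquad \int\varphi^2\psi_n\psi_{n'}\,dy=\mu_n\delta_{nn'} .
\end{equation}

Let $h^\kappa$ be the space of $a=\sum a_n\psi_n$ with $\|a\|_\kappa^2=\sum n^{2\kappa}|a_n|^2<\infty$. The operator $2-\mathcal D$ is the Laplacian on functions of the height $x$ on the sphere $S^4$. Hence $\|a\|_\kappa$ is equivalent to the norm of $\hat a$ in $H^{\kappa+1}(S^4)$. The space $H^5(S^4)$ is an algebra of bounded functions, and $\mathcal D^{-1}$ gains two derivatives. Since $\sech^2y=1-x^2$, Eq.~\eqref{leg} gives, for $j\ge1$,
\begin{equation}\label{alg}
|a(y)|\le C\|a\|_4\sech y,\qquad
\big\|(1-\pa_y^2)^{-1}(a^{(1)}\cdots a^{(2j+1)})\big\|_6\le C^j\,\|a^{(1)}\|_4\cdots\|a^{(2j+1)}\|_4 .
\end{equation}
Elements of $h^4$ belong to $H^5_{\rm loc}(\mathbb R)$ and are therefore of class $C^4$.

We shall use canonical variables $(\theta,p,Z,\bar Z)$ in $E^\kappa=\mathbb C^{2N}\times h^\kappa\times h^\kappa$, with the maximum norm. The $\theta_j$ are angles. In complex domains a barred variable is independent, and $|w|^2$ and ${\rm Re}\,w$ mean $w\bar w$ and $(w+\bar w)/2$. The vector field of a Hamiltonian $F$ is $X_F=(F_p,-F_\theta,-iF_{\bar Z},iF_Z)$, its flow is $\Phi_F^\tau$, and $\{F,\chi\}=dF\cdot X_\chi$. Additive constants are ignored.

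We call $F$ \emph{smoothing} on a domain $D\subset E^4$ if $X_F$ is a bounded analytic map from $D$ to $E^6$, and write $[F]_D=\sup_D\|X_F\|_{E^6}$. Remainders in Hamiltonians are measured in this norm. If the $2d$-neighborhood of $D'$ lies in $D$ and $[\chi]_D<d$, then for $|\tau|\le1$
\begin{equation}\label{cau}
[\{F,\chi\}]_{D'}\le\frac2d[F]_D[\chi]_D,\qquad [F\circ\Phi_\chi^\tau]_{D'}\le3[F]_D,\qquad
\sup_{D'}\|(d\Phi_\chi^\tau)^{\pm1}\|\le e^{[\chi]_D/d}.
\end{equation}
To see this, note that Cauchy's estimate bounds $dX_\chi:E^4\to E^6$ by $[\chi]_D/d$, and likewise for $F$. This gives the first inequality, for which no smallness is needed. The variational equation gives the third, in both $E^4$ and $E^6$. The second follows from $X_{F\circ\Phi}=(d\Phi)^{-1}X_F\circ\Phi$. The same statements hold when the variables $\theta,p$ are absent.

\subsection{The normal form}

Put $a=(U+iU_s)/(4\ve)$, $\tau=\ve^2s$ and $\Lambda=\ve^{-2}$, so that $U=2\ve(a+\bar a)$. Eq.~\eqref{fb} takes the form $i\pa_\tau a_n=\pa H/\pa\bar a_n$, with $M=\sum|a_n|^2$ and
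\begin{equation}\label{ham}
H=\Lambda M-\frac1{8\ve^4}\int\Big(\frac{U^2}2+\cos U-1\Big)dy=\Lambda M-\frac1{12}\int(a+\bar a)^4dy+O(\ve^2).
\end{equation}
By Eq.~\eqref{alg}, $H-\Lambda M$ is smoothing on every fixed ball of $h^4\times h^4$. Split the quartic term into parts $F_j$, $j=0,\pm2,\pm4$, with $\{F_j,M\}=ijF_j$. By Eq.~\eqref{cau}, the time-one flow of $\ve^2\sum_{j\ne0}F_j/(ij)$ moves $a$ by $O(\ve^2)$ and transforms $H$ into
\begin{equation}\label{av}
\Lambda M-\frac12\int|a|^4dy+O(\ve^2).
\end{equation}
Without the remainder, this Hamiltonian has the scalar breather $a=e^{-i(\Lambda-1)\tau}\varphi$.

For odd $n\geq3$ define
\begin{equation}\label{Om}
\Omega_n=\sqrt{(1-\mu_n)(1-3\mu_n)}=\frac{\sqrt{(n-2)(n-1)(n+2)(n+3)}}{n(n+1)},\qquad
b_n=\Big(\frac{1-\mu_n}{1-3\mu_n}\Big)^{1/4},\qquad b_n^\pm=\frac{b_n\pm b_n^{-1}}2 .
\end{equation}
The $\Omega_n$ increase from $\Omega_3=\sqrt{5/12}$ to $\Omega_\infty=1$. Both $1-\Omega_n$ and $b_n-1$ are $O(n^{-2})$.

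Fix a set $S=\{n_1<\dots<n_{N-1}\}$ of excited modes, to be chosen below. The other odd $n\ge3$ are called normal. Let $\xi\in\Pi_0=[1,2]^{N-1}$, let $\eta$ be small and let $0<\ve\le\eta^3$. We introduce $\theta=(\theta_0,\dots,\theta_{N-1})$, $p=(p_0,\dots,p_{N-1})$ and $Z$ by
\begin{equation}\label{co}
\begin{gathered}
a=e^{-i\theta_0}\Big(\sqrt{M_0+\eta^2J}\,\psi_1+\eta w\Big),\qquad w=\sum_{n\ge3}w_n\psi_n,\qquad w_n=b_n^+\zeta_n+b_n^-\bar\zeta_n,\\
\zeta_{n_j}=\sqrt{\xi_j+p_j}\,e^{-i\theta_j},\qquad \zeta_n=e^{i\theta_0}Z_n\ \ (n\text{ normal}),\qquad J=p_0+\sum|Z_n|^2-\sum|w_n|^2 .
\end{gathered}
\end{equation}
The map $\zeta_n\mapsto w_n$ preserves area. Hence $i\sum\bar a_n\,da_n$ equals $\eta^2(p\cdot d\theta+i\sum\bar Z_n\,dZ_n)$ up to a closed form, and the new Hamiltonian is Eq.~\eqref{av} divided by $\eta^2$. We use the domains
$$
D_r=\{|{\rm Im}\,\theta_j|<r,\ |p_j|<r,\ \|Z\|_4<r,\ \|\bar Z\|_4<r\},\qquad r\le1/4,
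$$
and allow $\xi$ in the complex $1/4$-neighborhood $\cO_0$ of $\Pi_0$. The function $J$ is smoothing because $b_n-1=O(n^{-2})$. Apart from $J$, the variable $Z$ enters $a$ through bounded diagonal maps. So a smoothing function of $a,\bar a$ remains smoothing in the new variables.

Let $W=\sum\mu_n[3({\rm Re}\,w_n)^2+({\rm Im}\,w_n)^2]$. The choice of $b_n$ gives $\sum|w_n|^2-W=\sum\Omega_n|\zeta_n|^2$. Expanding Eq.~\eqref{av} and using Eq.~\eqref{orth}, we obtain $\cN_0+\eta H_3+\eta^2H_4+O(\eta^3)$, where
\begin{equation}\label{exp}
\begin{gathered}
\cN_0=(\Lambda-1)p_0+\sum_{j\geq1}\Omega_{n_j}p_j+\sum_{n\ \rm normal}(\Lambda-1+\Omega_n)|Z_n|^2,\\
H_3=-2\int\varphi|w|^2\,{\rm Re}\,w\,dy,\qquad H_4=\frac{W^2-(J+W)^2}{2M_0}-\frac12\int|w|^4dy .
\end{gathered}
\end{equation}
Thus the $\Omega_n$ are the frequencies of the even internal modes of the breather.

To divide by combinations of frequencies we use the Fourier integral device of Ref.~\cite{BDM}. Extend $1/(i\Delta)$ from $|\Delta|\ge1$ to a smooth, odd, imaginary function on $\mathbb R$. This function and all its derivatives lie in $L^2$. Hence there is a real $f$ such that, for every $\delta>0$,
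\begin{equation}\label{ker}
\int(1+|\tau|)^5|f(\tau)|\,d\tau<\infty,\qquad \int f(\delta\tau)e^{i\Delta\tau}d\tau=\frac1{i\Delta}\quad\text{for real }|\Delta|\ge\delta .
\end{equation}
The flow of $\cN_0$ multiplies $\zeta_n$ by $e^{-i\Omega_n\tau}$, which is an isometry of every $h^\kappa$. Each monomial of $H_3$ oscillates with a frequency of modulus at least $2\Omega_3-1>1/4$. Therefore
\begin{equation}\label{chi}
\chi_3=\int f(\tau/4)\,H_3\circ\Phi_{\cN_0}^\tau\,d\tau
\end{equation}
is a smoothing cubic form in $\zeta,\bar\zeta$ with $\{\chi_3,\cN_0\}=H_3$. The time-one flow of $\eta\chi_3$ leads to the Hamiltonian
\begin{equation}\label{nf}
H^{(0)}=\cN_0+\eta^2\Big(H_4+\frac12\{H_3,\chi_3\}\Big)+O(\eta^3)\qquad\text{on }D_{1/8}\times\cO_0 .
\end{equation}

Let $\langle\cdot\rangle$ denote the average over $\theta$ at $p=Z=\bar Z=0$, and let $\Omega_S=(\Omega_{n_1},\dots,\Omega_{n_{N-1}})$. On this torus $J+W=-\Omega_S\cdot\xi$. The coefficient of $\eta^2$ in Eq.~\eqref{nf} therefore has the average
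\begin{equation}\label{tw}
\bar H(\xi)=-\frac{(\Omega_S\cdot\xi)^2}{2M_0}-\sum_{j,j'}B_{n_jn_{j'}}\xi_j\xi_{j'},\qquad
\sum_{j,j'}B_{n_jn_{j'}}\xi_j\xi_{j'}=\Big\langle\frac12\int|w|^4dy-\frac{W^2}{2M_0}-\frac12\{H_3,\chi_3\}\Big\rangle .
\end{equation}
Only the monomials $|\zeta_n|^2|\zeta_{n'}|^2$ survive the averaging. The symmetric coefficient $B_{nn'}$ depends on $n,n'$ and not on the rest of $S$.

\subsection{The choice of the excited modes}

We need the frequencies to vary with the amplitudes and to be free of resonances. Both properties can be secured by the choice of $S$.

\medskip
\noindent\textbf{Lemma 1.} \emph{There is a sequence $3=n_1<n_2<\dots$, with every $n_j+2$ prime, such that $\bar H$ is negative definite for every $N$.}

\medskip
\noindent\emph{Proof.} It suffices to make the matrix $(B_{n_jn_{j'}})$ positive definite.

We first compute $B_{33}$. Take $w_3=b_3\cos\theta-ib_3^{-1}\sin\theta$ with $\theta=\Omega_3\tau$, and $w_n=0$ for $n>3$. Here $b_3^2=2\Omega_3$ and $b_3^{-2}=6\Omega_3/5$, so
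$$
3({\rm Re}\,w_3)^2+({\rm Im}\,w_3)^2=A_0+A_2\cos2\theta,\qquad A_0=\tfrac{18}5\Omega_3,\qquad A_2=\tfrac{12}5\Omega_3,\qquad \langle|w_3|^4\rangle=\tfrac{11}{10}.
$$
Let $g_n=\int\varphi\psi_3^2\psi_n\,dy$. From $\psi_3=\sqrt{7/128}\,(5x^2-1)\sech y$ we find $\int\psi_3^4dy=7/352$, $g_3^2=7/5184$, and $g_n=0$ for $n>5$. The first two terms of the average in Eq.~\eqref{tw} are thus $7/640$ and $-11/640$.

For the third term, let $u_n+iv_n$ be the $w_n$-component of $X_{\chi_3}$ along this orbit. It contains only the harmonics $0,\pm2$ of $\theta$. The identity $\{\chi_3,\cN_0\}=H_3$ gives
$$
\dot u_n=(1-\mu_n)v_n+g_n\sin2\theta,\qquad \dot v_n=-(1-3\mu_n)u_n+g_n(A_0+A_2\cos2\theta).
$$
Moreover, $\{H_3,\chi_3\}=-2\sum g_n[(A_0+A_2\cos2\theta)u_n-v_n\sin2\theta]$. Solving the linear system, we obtain
$$
-\frac12\langle\{H_3,\chi_3\}\rangle=\sum_{n=3,5}g_n^2\left[\frac{A_0^2}{1-3\mu_n}+\frac{(1-\mu_n)A_2^2+4\Omega_3A_2+1-3\mu_n}{2(\Omega_n^2-4\Omega_3^2)}\right]=\frac{41}5g_3^2+\frac{269}{92}g_5^2 .
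$$
Hence $B_{33}\ge287/25920-1/160>0$.

Now let $n$ be large. Since $\int_{-1}^1P_n'^2dx=n(n+1)$, we have $\|\psi_n\|_{L^2}^2\le1/n$, and so $\sup\psi_n^2\le\|\psi_n\|_{L^2}\|\psi_n'\|_{L^2}\le n^{-1/2}$. With Eq.~\eqref{orth} this gives
$$
G_{n'n}:=\|\varphi\psi_{n'}\psi_n\|_{L^2}\le C(n')^{-1/4}n^{-1}.
$$
On the torus, the gradient of $H_3$ with respect to $\zeta,\bar\zeta$ is quadratic in the excited modes. By Bessel's inequality, the coefficient of a product of the modes $n'$ and $n$ has $h^0$-norm at most $CG_{n'n}$. By Eq.~\eqref{chi} the same holds for $\chi_3$. The bracket therefore contributes $O(G_{n'n'}G_{nn}+G_{n'n}^2)$ to $B_{n'n}$. The term $W^2$ contributes $O(\mu_{n'}\mu_n)$. For fixed $n'$ the function $\psi_{n'}$ is bounded by a multiple of $\varphi$, so $\int\psi_{n'}^2\psi_n^2dy=O(\mu_n)$. Since $\langle|w_n|^4\rangle\ge1$ when $|\zeta_n|=1$, we conclude that
$$
B_{n'n}=O(n^{-5/4})\quad(n'\text{ fixed}),\qquad B_{nn}\ge\frac12\int\psi_n^4dy-Cn^{-5/2}.
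$$
Finally, $P_n'(1)=1/\mu_n$ and $|P_n''|\le P_n''(1)\le1/(2\mu_n^2)$ on $[-1,1]$ \cite{Sz}. Thus $P_n'\ge1/(2\mu_n)$ for $1-\mu_n\le x\le1$, and
$$
\int\psi_n^4dy=c_n^4\int_{-1}^1(1-x^2)P_n'^4dx\ge\frac{c_n^4}{32\mu_n^2}\ge cn^{-2}.
$$
When a large index $n$ is added to a set whose matrix is positive definite, the Schur complement is at least $cn^{-2}-O(n^{-5/2})>0$. There are infinitely many primes, so the lemma follows by induction. $\square$

\medskip
From now on $S$ consists of the first $N-1$ terms of this sequence. For an integer vector, $|l|$ is the sum of the moduli of its entries.

\medskip
\noindent\textbf{Lemma 2.} \emph{There are $c>0$ and $\nu_0\ge2$ such that}
\begin{equation}\label{dio}
|l'\cdot\Omega_S+\sigma\Omega_n+\sigma'\Omega_{n'}|\ge c|l'|^{-\nu_0}
\end{equation}
\emph{for all $l'\in\mathbb Z^{N-1}\setminus\{0\}$, all $\sigma,\sigma'\in\{0,\pm1\}$ and all $n\le n'$ that are normal or infinite.}

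\medskip
\noindent\emph{Proof.} Denote the sum by $\Delta$. We first show that $\Delta\neq0$. Put two indices in the same class if the ratio of their frequencies is rational. Square roots of distinct square-free integers are linearly independent over $\mathbb Q$ \cite{Be}. If $\Delta=0$, the terms of each class must therefore cancel separately.

The prime $n_j+2\ge5$ divides $(n-2)(n-1)(n+2)(n+3)$ exactly once for $n=n_j$, and does not divide it for odd $3\le n<n_j$. So $n_j$ is the least index in its class, and this class contains neither $\infty$ nor another element of $S$. Choose $j$ with $l'_j\ne0$. Then $|l'_j|\Omega_{n_j}$ equals one frequency from the interval $(\Omega_{n_j},1)$, or the difference or the sum of two such frequencies. The first two cases are impossible because $\Omega_{n_j}>1/2$. The third requires $|l'_j|=3$ and $\Omega_{n_j}<2/3$, that is, $n_j=3$. It then gives $\Omega_n^2\le(3\Omega_3/2)^2=15/16<\Omega_{11}^2$, so $n$ is $5$, $7$ or $9$. These frequencies are rational multiples of $\sqrt{42}$, $\sqrt3$ and $\sqrt{462}$, whereas $\Omega_3=\sqrt{15}/6$. This contradiction proves that $\Delta\ne0$.

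Next we apply Liouville's argument. Multiplying $\Delta$ by the denominators in Eq.~\eqref{Om} gives a nonzero algebraic integer of degree at most $2^{N+1}$. Its conjugates are polynomially bounded, and their product has modulus at least one. Hence $|\Delta|\ge c(|l'|nn')^{-C_1}$, where infinite indices are omitted from the product.

To remove the dependence on $n,n'$, recall that $1-\Omega_n=O(n^{-2})$, and take $C_2$ large. If $n\ge C_2|l'|^{C_1}$, replace both indices by $\infty$. The error is less than half of the lower bound for the new sum, and Eq.~\eqref{dio} follows. If $n<C_2|l'|^{C_1}$ and $n'\ge C_2(|l'|n)^{C_1}$, replace only $n'$ in the same way. In the remaining case both indices are bounded by a power of $|l'|$. $\square$

\section{The convergent iteration method}

\subsection{The linear equation}

We consider normal forms
\begin{equation}\label{N}
\cN=\varpi\cdot p+\bar Z\cdot(\Lambda+\cA)Z,\qquad \varpi=(\varpi_0,\varpi').
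\end{equation}
Let $|\cA|$ be the larger of the norms of $\cA$ and its transpose as maps $h^4\to h^6$. By duality and interpolation, $|\cA|$ also bounds their norms as maps $h^\kappa\to h^{\kappa+2}$ for $-6\le\kappa\le4$. For $\cN_0$ we have $\varpi^0=(\Lambda-1,\Omega_S)$ and $\cA^0={\rm diag}(\Omega_n-1)$. If $\cN$ is real, $\cA$ is compact and Hermitian on $h^0$. Its spectrum $\Sigma$ contains zero, and we put
$$
\Sigma_0=\Sigma-\Sigma,\qquad \Sigma_{\pm1}=\pm\Sigma,\qquad \Sigma_{\pm2}=\pm(\Sigma+\Sigma).
$$

Give weight $2$ to $p$ and weight $1$ to $Z,\bar Z$. Let $\cT F$ be the part of the Taylor series of $F$ of weight at most $2$, and call such a function a \emph{jet}. Each weight can be extracted by averaging over rotations of $p,Z,\bar Z$, so $[\cT F]_{D_r}\le3[F]_{D_r}$.

A jet is a sum of components $R_{l,q}$ proportional to $e^{il\cdot\theta}$, where $l=(l_0,l')\in\mathbb Z^N$ and $q$ is the degree in $Z$ minus the degree in $\bar Z$. Let $|R_{l,q}|$ be the sum of the norms of the coefficients of a component. We use $\|\cdot\|_6$ for terms linear in $Z,\bar Z$ and the operator norm $|\cdot|$ for quadratic terms. For $1/16\le r\le1/8$, Cauchy's estimates give
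\begin{equation}\label{fou}
|R_{l,q}|\le Ce^{-|l|r}[R]_{D_r},\qquad [R_{l,q}]_{D_r}\le C(1+|l|)e^{|l|r}|R_{l,q}| .
\end{equation}
The operator $\mathcal L=\{\,\cdot\,,\cN\}$ preserves $l$, $q$ and the weight.

\medskip
\noindent\textbf{Lemma 3.} \emph{Let $\cN$ be real, $|\cA|\le|\cA^0|+1$ and $0<\delta\le1$. If}
\begin{equation}\label{mel}
{\rm dist}(l\cdot\varpi-q\Lambda,\ \Sigma_q)\ge\delta,
\end{equation}
\emph{then $\mathcal L$ has an inverse of norm at most $C\delta^{-6}$ on the components of type $(l,q)$.}

\medskip
\noindent\emph{Proof.} The group $e^{i\tau\cA}$ is unitary on $h^0$. The formula $e^{i\tau\cA}=1+i\int_0^\tau\cA e^{i\tau'\cA}d\tau'$ shows successively that its norm on $h^{2j}$ is at most $C(1+|\tau|)^j$ for $j=1,2,3$. The same holds for the transpose. Hence $|R_{l,q}\circ\Phi_\cN^\tau|\le C(1+|\tau|)^5|R_{l,q}|$, and the operator
$$
R_{l,q}\longmapsto\int f(\delta\tau)\,R_{l,q}\circ\Phi_\cN^\tau\,d\tau
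$$
has norm at most $C\delta^{-6}$. The coefficients of a jet are bounded forms on $h^0$, so they are determined by their elements in an orthonormal eigenbasis of $\cA$. The operator $\mathcal L$ multiplies each element by a number $i\Delta$ with $\Delta\in l\cdot\varpi-q\Lambda-\Sigma_q$. By Eq.~\eqref{ker}, the integral divides it by $i\Delta$. $\square$

\subsection{The iteration}

Set $\nu_1=3N+9\nu_0$, $e_0=C_0\eta^2$, $\rho_0=1/4$ and
$$
e_m=e_0^{(3/2)^m},\quad r_m=\frac{1+2^{-m}}{16},\quad d_m=\frac{2^{-m}}{1000},\quad K_m=\frac2{d_m}\ln\frac1{e_m}=3^mK_0,\quad
\delta_m=K_m^{-\nu_1},\quad \rho_{m+1}=\frac{\delta_m^6}{K_m^2}.
$$
For every fixed $C$, the quantity $K_m^Ce_m^{1/10}$ tends to zero with $\eta$, uniformly in $m$. We use this repeatedly.

We construct compact sets $\Pi_0\supset\Pi_1\supset\cdots$, with complex $\rho_m$-neighborhoods $\cO_m$, and Hamiltonians
\begin{equation}\label{ind}
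H^{(m)}=\cN_m+R_m+Y_m,\qquad \cT R_m=R_m,\quad \cT Y_m=0,\qquad [R_m]\le e_m,\quad [Y_m]\le(2-2^{-m})e_0 .
\end{equation}
They are analytic on $D_{r_m}\times\cO_m$ and real for real $\xi$. The coefficients $(\varpi^m,\cA^m)$ of the normal forms satisfy
\begin{equation}\label{inc}
|\varpi^{j+1}-\varpi^j|+|\cA^{j+1}-\cA^j|\le Ce_j\quad\text{on }\cO_{j+1},\qquad j<m .
\end{equation}
For $m=0$ this is Eq.~\eqref{nf}, provided $C_0$ is large.

Suppose that step $m$ has been reached. Let $\Pi_{m+1}$ be the set of $\xi\in\Pi_m$ for which $\cN_m$ satisfies Eq.~\eqref{mel} with $\delta=\delta_m$ for all $|l|\le K_m$, $|q|\le2$, $(l,q)\ne(0,0)$.

By Cauchy's estimate, the $j$th increment in Eq.~\eqref{inc} has Lipschitz constant at most $Ce_j/\rho_{j+1}$ on the $\rho_{j+1}/2$-neighborhood of $\Pi_{j+1}$. These constants sum to less than one. Moving $\xi$ from a point of $\Pi_{m+1}$ by less than $\rho_{m+1}$ therefore changes $\mathcal L$ on the above components by at most $CK_m\rho_{m+1}=C\delta_m^6/K_m$. By the Neumann series, the bound of Lemma 3 holds throughout $\cO_{m+1}$, and the inverse is analytic in $\xi$.

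We now omit the index $m$. For a jet $F$, let $\Gamma F$ be the sum of $\mathcal L^{-1}F_{l,q}$ over these components. Eq.~\eqref{fou} gives $[\Gamma F]\le K^C[F]$. Each use of Eq.~\eqref{cau} below reduces $r$ by $2d$, and the total loss is less than $r_m-r_{m+1}$. Note also that $1/d\le K$.

The bracket of terms of weights $j$ and $j'$ has weight $j+j'-2$, and $Y$ contains only weights $\ge3$. So the operator $\mathcal BF=\cT\{Y,\Gamma F\}$ raises the weight, and $\mathcal B^3=0$. Put
$$
\tilde R=R+\mathcal BR+\mathcal B^2R,\qquad \chi=\Gamma\tilde R .
$$
Then
\begin{equation}\label{Rt}
\tilde R=R+\cT\{Y,\chi\},\qquad [\tilde R-R]\le K^Ce_0e_m,\qquad [\chi]\le K^Ce_m .
\end{equation}
We have $\{\cN,\chi\}=-\tilde R+\tilde R_{0,0}+\tilde R^{>}$, where $\tilde R^{>}$ collects the harmonics with $|l|>K$. Eq.~\eqref{fou} gives $[\tilde R^{>}]\le K^Ce^{-Kd/2}e_m=K^Ce_m^2$. In particular $[\{H^{(m)},\chi\}]\le K^Ce_m$, whatever the size of $\Lambda$. Taylor's formula yields
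$$
H^{(m)}\circ\Phi_\chi^1=\cN+\tilde R_{0,0}+Y+(1-\cT)\{Y,\chi\}+R',
$$
$$
R'=\tilde R^{>}+\{R,\chi\}+\int_0^1(1-\tau)\{\{H^{(m)},\chi\},\chi\}\circ\Phi_\chi^\tau\,d\tau,\qquad [R']\le K^Ce_m^2 .
$$
We define
$$
\cN_{m+1}=\cN+\tilde R_{0,0},\qquad R_{m+1}=\cT R',\qquad Y_{m+1}=Y+(1-\cT)(\{Y,\chi\}+R').
$$
The function $\cN_{m+1}$ has the form \eqref{N} and obeys Eq.~\eqref{inc}. Moreover, $[R_{m+1}]\le K^Ce_m^2\le e_{m+1}$ and $[Y_{m+1}-Y]\le K^Ce_0e_m\le2^{-m-1}e_0$. All the operations preserve reality. This completes the induction.

\subsection{The admissible amplitudes}

It remains to show that $\Pi=\bigcap\Pi_m$ is large. By Eq.~\eqref{Rt}, the first correction to $\cN_0$ is $(R_0)_{0,0}+O(K_0^Ce_0^2)$ on $\cO_1$. Its leading part is $O(\eta^2)$ on the fixed domain $\cO_0$, and its contribution to $\varpi'$ there is $\eta^2\nabla\bar H(\xi)+O(\eta^3)$. All the other corrections together have Lipschitz constant at most $K_0^Ce_0^2/\rho_1+C\sum_{j\ge1}e_j/\rho_{j+1}=o(\eta^{5/2})$. Thus on $\Pi_m$, for $m\ge1$,
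\begin{equation}\label{lip}
\Lip\varpi_0^m+\Lip\cA^m\le C\eta^2,\qquad \Lip\big((\varpi^m)'-\eta^2\nabla\bar H\big)\le\eta^{5/2}.
\end{equation}

Consider first $|l|\le K_*:=\eta^{-1/\nu_0}$. For $\cN_0$, the divisors in Eq.~\eqref{mel} are
$$
(l_0-q)(\Lambda-1)+l'\cdot\Omega_S-\sigma\Omega_n-\sigma'\Omega_{n'},\qquad \sigma+\sigma'=q,
$$
with $\sigma,\sigma',n,n'$ as in Lemma 2. If $l_0\ne q$, their modulus exceeds one, since $\Lambda\ge\eta^{-6}$. If $l_0=q$ and $l'\ne0$, Lemma 2 applies. If $l_0=q$ and $l'=0$, then $q\ne0$ and the modulus is at least $\Omega_3$. In all cases it is at least $c(1+|l|)^{-\nu_0}\ge c'\eta$. Passing from $\cN_0$ to $\cN_m$ changes the distance in Eq.~\eqref{mel} by at most $C\eta^2(1+|l|)\le C\eta^{3/2}$. The distance therefore remains larger than $\delta_m$ when $|l|\le K_m$. These harmonics exclude no parameters. In particular $\Pi_1=\Pi_0$, because $K_0<K_*$.

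Now let $K_*<|l|\le K_m$ and write $\delta=\delta_m$. Order the positive and the negative eigenvalues $\lambda_j^\pm$ of $\cA^m$ by decreasing modulus, adding zeros if necessary. Since $\cA^m$ maps $h^0$ boundedly into $h^2$, the min-max principle and Eq.~\eqref{lip} give
$$
|\lambda_j^\pm|\le Cj^{-2},\qquad \Lip\lambda_j^\pm\le C\eta^2 .
$$
The eigenvalues with $j>\delta^{-1/3}$, together with zero, lie in $[-C\delta^{2/3},C\delta^{2/3}]$. Each of them is within $\delta$ of one of $C\delta^{-1/3}$ constants. Consequently, if Eq.~\eqref{mel} fails, then
\begin{equation}\label{res}
|l\cdot\varpi^m(\xi)-q\Lambda-\lambda(\xi)|<3\delta
\end{equation}
for one of at most $C\delta^{-2/3}$ functions $\lambda$, each with $\Lip\lambda\le C\eta^2$.

Since $\varpi_0^m=\Lambda+O(1)$, Eq.~\eqref{res} requires $|l_0|\le2+C(1+|l'|)/\Lambda$, and hence $|l'|>K_*/2$. Consider a line in the direction $-l'$. By Lemma 1 and Eq.~\eqref{lip}, the difference quotients of the function in Eq.~\eqref{res} between points of $\Pi_m$ on this line are at least
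$$
\eta^2\big(c|l'|-C\eta^{1/2}|l'|-C|l_0|-C\big)\ge\eta^2 .
$$
By Fubini's theorem, Eq.~\eqref{res} holds on a set of measure at most $C\delta/\eta^2$. Summing over $\lambda$, $q$, $l$ and $m$, we obtain
\begin{equation}\label{meas}
{\rm meas}(\Pi_0\setminus\Pi)\le\frac C{\eta^2}\sum_{K_m>K_*}K_m^{N-\nu_1/3}\le\frac C{\eta^2}K_*^{-3\nu_0}=C\eta .
\end{equation}

\section{The multi-component vector breather}

Returning to the field $U$, we arrive at the main result.

\medskip
\noindent\textbf{Theorem.} \emph{Let $N\ge2$ and let $3=n_1<\dots<n_{N-1}$ be as in Lemma 1. There are $\eta_0,C>0$ with the following property. For all $0<\eta<\eta_0$ and $0<\ve\le\eta^3$ there is a compact set $\Pi\subset[1,2]^{N-1}$ of measure at least $1-C\eta$ such that, for each $\xi\in\Pi$, Eq.~\eqref{fb} has a real $C^4$ solution on the whole plane of the form}
\begin{equation}\label{vb}
U=4\ve\sech y\,\Big\{\sqrt2\cos\theta_0+\eta\sum_{j=1}^{N-1}\sqrt{\xi_j}\,c_{n_j}P'_{n_j}(\tanh y)\big[b_{n_j}^+\cos(\theta_0+\theta_j)+b_{n_j}^-\cos(\theta_0-\theta_j)\big]+\mathcal R(y,\theta)\Big\}.
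\end{equation}
\emph{Here $\theta_j=\hat\om_js+\theta_j^0$, with arbitrary real phases $\theta_j^0$. The frequencies}
\begin{equation}\label{fr}
\hat\om_0=1-\ve^2+O(\ve^2\eta^2),\qquad \hat\om_j=\ve^2\Omega_{n_j}+O(\ve^2\eta^2)\quad(j\ge1)
\end{equation}
\emph{are rationally independent. The function $\mathcal R$ is even in $y$, analytic and $2\pi$-periodic in each $\theta_j$, and $|\mathcal R|\le C\eta^{3/2}$ for all real $y$ and $\theta$. Solutions of the linearized equation with even initial data in $h^4\times h^4$ grow at most polynomially in $s$.}

\medskip
\noindent\emph{Proof.} The measure of $\Pi$ is given by Eq.~\eqref{meas}. Fix $\xi\in\Pi$, and let $\Psi_m$ be the composition of the first $m$ maps $\Phi_\chi^1$, so that $H^{(0)}\circ\Psi_m=H^{(m)}$. Eqs.~\eqref{cau} and \eqref{Rt} give $\|d\Psi_m\|\le2$ and $\|\Psi_{m+1}-\Psi_m\|\le2K_m^Ce_m$. So the $\Psi_m$ converge uniformly on $D_{1/16}$ to an analytic map $\Psi$ with $\|\Psi-{\rm id}\|\le\eta^{3/2}$. Passing to the limit in $X_{H^{(0)}}\circ\Psi_m=d\Psi_m\,X_{H^{(m)}}$, we obtain
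$$
X_{H^{(0)}}\circ\Psi=d\Psi\,X_{\cN_\infty+Y_\infty},\qquad \cT Y_\infty=0 .
$$
The Hamiltonian $\cN_\infty+Y_\infty$ has the exact solutions $p=Z=\bar Z=0$, $\theta=\varpi^\infty\tau+\theta^0$. Undoing the changes of variables gives solutions $a$ of the Hamiltonian system \eqref{ham} that are analytic in $\theta$ with values in $h^4$. Hence $U=2\ve(a+\bar a)$ is a $C^4$ solution of Eq.~\eqref{fb}.

The map $\Psi$ changes $a$ by $O(\eta^{3/2})$ in $h^4$. The flow of $\eta\chi_3$ leaves $\theta_0$ fixed, because $\chi_3$ does not depend on $p_0$. It moves the other variables by $O(\eta)$, and so by Eq.~\eqref{co} it changes $a$ by $O(\eta^2)$. The transformation leading to Eq.~\eqref{av} changes $a$ by $O(\ve^2)$. Eq.~\eqref{vb} now follows from Eq.~\eqref{co} and the first inequality in Eq.~\eqref{alg}.

Eq.~\eqref{fr} follows from $\hat\om=\ve^2\varpi^\infty$ and Eq.~\eqref{inc}. For $l\ne0$ and large $m$, Eq.~\eqref{mel} with $q=0$ gives $|l\cdot\varpi^\infty|\ge\delta_m-C|l|e_m>0$. This proves the rational independence.

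Finally, $\cT Y_\infty=0$ makes the linearized system triangular. The variation of $p$ is constant. That of $Z$ evolves with the generator $-i(\Lambda+\cA^\infty)$ under a bounded force. That of $\theta$ is the integral of a bounded linear function of the other two. The group $e^{-i\tau\cA^\infty}$ grows at most polynomially on $h^4$, as in Lemma 3. The differentials of all the changes of variables are bounded on the torus and have bounded inverses, so the last statement follows. $\square$

\medskip
Since $b_n^\pm>0$, each harmonic written in Eq.~\eqref{vb} has a nonzero coefficient in the exact solution when $\eta$ is small. The wave therefore cannot be described with fewer than $N$ frequencies.

For $N=2$ and zero phases, Eqs.~\eqref{sy} and \eqref{vb} give the following solution of Eq.~\eqref{ge}:
\begin{equation}\label{two}
\begin{aligned}
U(z,t)=4\ve\sech\frac{z-V_0t}{\ell}\,\Big\{&\sqrt2\cos(\tilde kz-\tilde\om t)
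+\eta\sqrt{\frac{7\xi_1}{128}}\Big(5\tanh^2\frac{z-V_0t}{\ell}-1\Big)\\
&\times\Big(b_3^+\cos[(\tilde k+Q)z-(\tilde\om+\Omega)t]+b_3^-\cos[(\tilde k-Q)z-(\tilde\om-\Omega)t]\Big)+O(\eta^{3/2})\Big\}.
\end{aligned}
\end{equation}
Its parameters are
\begin{equation}
(\tilde\om,\tilde k)=\hat\om_0\,(\om,k),\qquad (\Omega,Q)=\hat\om_1\,(\om,k),\qquad
\hat\om_1=\ve^2\Big(\sqrt{\tfrac5{12}}+O(\eta^2)\Big),\qquad
b_3^\pm=\tfrac12\Big[\big(\tfrac53\big)^{1/4}\pm\big(\tfrac35\big)^{1/4}\Big].
\end{equation}

\section{Conclusion}

We have shown that the generalized equation \eqref{ge}, with coefficients of the family \eqref{fb}, has exact vector breathers with components at the sum and difference frequencies and wave numbers. The pulse of Ref.~\cite{A1} is a formal approximation with two frequencies. The wave \eqref{vb} solves the full equation for all time, has any prescribed number of independent frequencies, and satisfies $|U|\le C\ve\sech y$ everywhere.

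We list three special cases, taking $\alpha_0=1$.

For $\om=\ell=1$ and $k=V_0=0$, the nonzero coefficients are $\alpha=1$ and $\beta=\nu=-1$. The theorem gives standing quasi-periodic breathers of the regularized sine-Gordon equation
\begin{equation}
U_{tt}-U_{zz}-U_{zztt}+\sin U=0 .
\end{equation}
Equations of this type are used for dislocations and long Josephson junctions with strong dispersion \cite{BKM,BC}. Eq.~\eqref{two} exhibits a splitting of the breather frequency of the kind reported in Ref.~\cite{BC} for a nearby value of the dispersion parameter.

For $\om=\ell=1$, $k=0$ and arbitrary $V_0$, we obtain moving breathers of Eq.~\eqref{ge} with
$$
\alpha=1,\quad\beta=V_0^2-1,\quad\gamma=2V_0,\quad\delta=-V_0^2,\quad\mu=-2V_0,\quad\nu=-1,\quad\rho=\vartheta=0 .
$$

For $|V_0|<1$, $\om=1/\ell=(1-V_0^2)^{-1/2}$ and $k=\om V_0$, the second-order part is that of the ordinary sine-Gordon equation:
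\begin{equation}
U_{tt}-U_{zz}-\frac{(\pa_t+V_0\pa_z)^2(V_0\pa_t+\pa_z)^2}{(1-V_0^2)^2}\,U+\sin U=0 .
\end{equation}

The sine entered the proof only through the expansion \eqref{ham}. The theorem therefore remains true when $\sin U$ is replaced by any real odd function $U-U^3/6+O(U^5)$ that is analytic near zero, including the cubic polynomial. This is in contrast with the breathers of the ordinary sine-Gordon equation, which generic changes of the nonlinearity destroy \cite{De,GGSZ}.

The result does not cover all the coefficients considered in Ref.~\cite{A1}. It requires a flat dispersion relation, and it does not include the Boussinesq, Born-Infeld or polarization terms. In our solutions the sum and difference components accompany a stronger carrier, so we make no claim about the exactness of the particular profile found in Ref.~\cite{A1}. A set of amplitudes of measure $O(\eta)$ is excluded. Stability is established only in the linear sense and only for even perturbations.

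\end{document}
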